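\documentclass{article}
\usepackage{geometry,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
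\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Dyer}{\mathsf{Dyer}}
\newcommand{\Inv}{\mathsf{Inv}}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\ad}{ad}

\title{Extended weak order and Bruhat decompositions\\ of Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The biclosed sets of roots of a Coxeter group $W$ form its extended weak order. We give them a Lie-theoretic meaning when $W$ is the Weyl group of a symmetrizable Kac--Moody algebra. A set of positive real roots is biclosed if and only if it is the inversion set of a Borel subalgebra. This holds if and only if the associated subgroup of the Kac--Moody group, over any field, gives a Bruhat decomposition of the flag variety. For every biclosed set, we show that the closure order on the cells is Dyer's twisted Bruhat order, and we count the points in an intersection of opposite cells using a reflection order. The proofs rest on the fact that the Borel subalgebras form a complete lattice. Extended weak order is a quotient of this lattice, just as it is a quotient of the lattice of translation-invariant total orders in affine type $A$.
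\end{abstract}

\tableofcontents

\section{Introduction}

Let $W$ be a Coxeter group with positive roots $\Phi^+$. Its \newword{extended weak order} $\Dyer(W)$ is the containment order on the \newword{biclosed} subsets of $\Phi^+$. The finite biclosed sets are the inversion sets of elements of $W$, and Dyer proposed to regard the others as generalized elements of $W$ \cite{Dyer2019}. Each biclosed set defines a \newword{twisted Bruhat order} on $W$ \cite{Dyer1992,Edgar}, which imitates the closure order on Schubert cells. For a finite Weyl group, the geometry behind this is classical: biclosed sets correspond to the Borel subalgebras containing a fixed Cartan subalgebra, and each of these gives a Bruhat decomposition of the flag variety. For the affine symmetric group, $\Dyer(W)$ is a quotient of the lattice of translation-invariant total orders (TITOs) of $\ZZ$ \cite{BS2022}, whose structure was studied by Barkley \cite{Barkley}. A TITO also describes a Borel subalgebra, since it says which periodic $\ZZ\times\ZZ$ matrices are upper triangular.

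The goal of this article is to show that every biclosed set has such a geometry, in every symmetrizable Kac--Moody type. Let $\fg$ be a symmetrizable Kac--Moody algebra with Cartan subalgebra $\fh$, Weyl group $W$, and real roots $\Phi$. Let $X$ be the flag variety of the Kac--Moody group over a field $k$, and let $x_w\in X$ be the point indexed by $w\in W$. For $B\subseteq\Phi^+$, put
\[ H=H_B=(\Phi^+\setminus B)\cup(-B). \]
Let $U_H$ be the group generated by the root groups $U_\gamma$ with $\gamma\in H$, and let $X_w^H=U_Hx_w$. Our main results are the next two theorems.

\begin{theorem}\label{thm:main}
The following are equivalent, for a set $B\subseteq\Phi^+$ and a field $k$:
\begin{itemize}
\item[(a)] $B$ is biclosed;
\item[(b)] There is a decomposition $\fg=\fp\oplus\fh\oplus\fp'$, with $\fp$ and $\fp'$ both $\fh$-stable subalgebras, such that the real roots of $\fp$ are exactly $H_B$;
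\item[(c)] $X$ is the disjoint union of the cells $X_w^{H_B}$ for $w\in W$.
\end{itemize}
\end{theorem}

The twisted order $\leq_H$, its labeled edges $\to$, and the twisted length $\ell_H$ are recalled in Section~\ref{sec:twisted}.

\begin{theorem}\label{thm:geometry}
Let $B$ be biclosed and $H=H_B$.
\begin{itemize}
\item[(a)] If $k$ is algebraically closed, then $\overline{X_w^H}=\bigsqcup_{v\leq_H w}X_v^H$.
\item[(b)] There is a reflection order $\prec$ having $B$ as an initial section. Fix any such order, and let $\prec_B$ list $\Phi^+\setminus B$ first and $B$ second, each in the order $\prec$. If $k=\FF_q$, then
\[ \bigl|X_w^H\cap X_v^{-H}\bigr|=\sum q^{(\ell_H(w)-\ell_H(v)-r)/2}(q-1)^r, \]
summed over the paths $v=z_0\to\cdots\to z_r=w$ whose labels increase under $\prec_B$.
\end{itemize}
\end{theorem}

Both sides in (b) are finite when the twisted interval $[v,w]$ is finite. For $B=\varnothing$, the sum is Dyer's formula for the Kazhdan--Lusztig $R$-polynomial \cite{Dyer1993}; see \cite{Dyer1992} for the twisted theory.

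Decompositions of this kind, and their relation to twisted Bruhat orders, go back to Billig and Dyer \cite{BD}. The case where $B$ is the positive system of a standard parabolic subgroup underlies work of Bao and He on total positivity \cite{BaoHe}. Related point counts were given by Muthiah and Orr \cite{MO}, and Sykes \cite{Sykes} has recently studied buildings governed by twisted Bruhat orders. In affine type, the additively closed halves of the root system were classified by Jakobsen--Kac \cite{JK} and Futorny \cite{Futorny}. To our knowledge, the earlier constructions of Bruhat decompositions all start from such a half of the \emph{full} root system, imaginary roots included. A biclosed set need not come from one.

\begin{example}\label{ex:tito}
In type $\widetilde A_3$, take the TITO
\[ \cdots\prec 1\prec 3\prec 5\prec\cdots\prec 4\prec 2\prec 0\prec\cdots \]
from \cite{Barkley}. In the notation used there, $H$ consists of the roots $\widetilde\alpha_{a,b}$ with $a\prec b$. We have $\widetilde\alpha_{1,3}+\widetilde\alpha_{3,5}=\delta$ and $\widetilde\alpha_{4,2}+\widetilde\alpha_{2,0}=-\delta$. So $H$ is not cut out by linear functionals, and an additively closed set of roots containing $H$ contains both $\delta$ and $-\delta$. The subalgebra $\fp$ must contain only part of the root space $\fg_\delta$.
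\end{example}

We do not split the imaginary root spaces by hand. Instead we obtain $\fp$ as a join in a lattice. For a subalgebra $\fp_0$ as in Theorem~\ref{thm:main}(b), we define in Section~\ref{sec:borel} a \newword{weak order based at $\fp_0$}, denoted $\Inv(\fp_0)$. For the standard choice $\fp_0=\fn^+$, its elements correspond to all such subalgebras $\fp$.

\begin{theorem}\label{thm:lattice}
For every $\fp_0$, the poset $\Inv(\fp_0)$ is a complete lattice. Taking real roots gives a surjective complete lattice homomorphism $\Inv(\fn^+)\to\Dyer(W)$.
\end{theorem}

In particular, for these Weyl groups, $\Dyer(W)$ is a complete lattice and every biclosed set is an initial section of a reflection order. Dyer conjectured both statements for all Coxeter groups \cite{Dyer2019}; see \cite{BS2023} for affine type and \cite{Rank3} for rank three. We do not treat other Coxeter groups here.

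Several ingredients have precedents. The elements of $\Inv(\fn^+)$ are coisotropic subalgebras in the sense of Lie bialgebras (see \cite{Zambon}). Our way of reflecting them is analogous to the reflection of right coideal subalgebras by Heckenberger and Schneider \cite{HS}. Lemma~\ref{lem:wall} is a Lie algebra version of \cite[Theorem 1.8]{Dyer2019}. The point count combines Deodhar's gallery recursion \cite{Deodhar} with Dyer's Hecke algebra method \cite{Dyer1993}.

Section~\ref{sec:background} collects background. In Section~\ref{sec:borel} we study the lattice of Borel subalgebras, and in Section~\ref{sec:dyer} we map it onto $\Dyer(W)$. Section~\ref{sec:flag} turns to the flag variety and completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:geometry}.

\section{Background}\label{sec:background}

\subsection{Kac--Moody algebras}

Let $\fg=\fn^-\oplus\fh\oplus\fn^+$ be the complex Kac--Moody algebra of a symmetrizable generalized Cartan matrix of finite size \cite{Kac}. Put $\fm=\fn^-\oplus\fn^+$. A subspace is \newword{graded} if it is $\fh$-stable. We write $\cU$ for universal enveloping algebras.

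The invariant symmetric form $(\cdot|\cdot)$ pairs $\fg_\mu$ perfectly with $\fg_{-\mu}$. For every root $\mu$, there is a nonzero $h_\mu\in\fh$ such that
\begin{equation}\label{eq:cartan}
[x,y]=(x|y)\,h_\mu\qquad\text{for } x\in\fg_\mu,\ y\in\fg_{-\mu}.
\end{equation}
Let $x\mapsto x^*$ be the negative of the compact involution. It is an antilinear anti-automorphism exchanging $\fg_\mu$ and $\fg_{-\mu}$. The Hermitian form $\langle x,y\rangle=(x|y^*)$ satisfies $\langle[z,x],y\rangle=\langle x,[z^*,y]\rangle$. It is positive definite on $\fm$ by a theorem of Kac and Peterson \cite[Theorem 11.7]{Kac}. The symbol $\perp$ always refers to this Hermitian form.

For a real root $\gamma\in\Phi$, the space $\fg_\gamma$ is a line, and $\fg_{\pm\gamma}$ generate a copy $\fsl_2^\gamma$ of $\fsl_2$ acting locally finitely on $\fg$. Let $\alpha$ be simple and $s=s_\alpha$. The sum $\fu_\alpha$ of the positive root spaces other than $\fg_\alpha$ is a subalgebra and an $\fsl_2^\alpha$-module. The automorphism $\tilde s=\exp(\ad f_\alpha)\exp(-\ad e_\alpha)\exp(\ad f_\alpha)$ commutes with $*$, sends $\fg_\mu$ to $\fg_{s\mu}$, and preserves every $\fsl_2^\alpha$-submodule. Its square acts on each root space by a sign.

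\subsection{Biclosed sets}

\begin{definition}
A set $\Gamma\subseteq\Phi$ is \newword{closed} if $(\RR_{\geq0}\alpha+\RR_{\geq0}\beta)\cap\Phi\subseteq\Gamma$ for all $\alpha,\beta\in\Gamma$. A set $B\subseteq\Phi^+$ is \newword{biclosed} if $B$ and $\Phi^+\setminus B$ are closed. A \newword{half} is a set $H$ with $\Phi=H\sqcup -H$.
\end{definition}

Each half equals $H_B$ for a unique $B\subseteq\Phi^+$.

\begin{lemma}\label{lem:half}
$B$ is biclosed if and only if $H_B$ is closed.
\end{lemma}
\begin{proof}
If $H_B$ is closed, then so are $H_B\cap\Phi^+=\Phi^+\setminus B$ and $(-H_B)\cap\Phi^+=B$. If it is not closed, then three of its roots satisfy a linear relation with positive coefficients. They do not all have the same sign. If two are positive, then $\Phi^+\setminus B$ is not closed. If two are negative, then $B$ is not closed.
\end{proof}

For a simple reflection $s=s_\alpha$, define $s\cdot B$ by $H_{s\cdot B}=sH_B$. This is an involution preserving biclosedness. We have $\alpha\in s\cdot B$ if and only if $\alpha\notin B$. For a positive root $\beta\neq\alpha$, we have $\beta\in s\cdot B$ if and only if $s\beta\in B$.

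The \newword{depth} of $\gamma\in\Phi^+$ is $\dep\gamma=(\ell(s_\gamma)+1)/2$. Let $\Phi_d$ be the finite set of positive roots of depth at most $d$, so that $\Phi_1$ is the set of simple roots. We use the following standard facts (see \cite[Section 4.6]{BB}). If $\alpha\neq\gamma$ is simple, then $s_\alpha$ changes the depth of $\gamma$ by at most $1$. If it lowers the depth, then $\gamma=s_\alpha\gamma+c\alpha$ with $c>0$. The depth of a non-simple root is lowered by some simple reflection.

If $P$ is a plane spanned by two real roots, then $\Phi\cap P$ is the root system of a dihedral reflection subgroup $W_P$, of order $2m$ with $2\leq m\leq\infty$ (see \cite{Dyer1993}). A \newword{base} of $P$ is a $W_P$-translate $\{\alpha,\beta\}$ of the simple system of $\Phi^+\cap P$. The positive roots for this base are, in angular order,
\[ \alpha=\eta_1,\ \eta_2,\ \eta_3,\ \ldots,\ \eta'_3,\ \eta'_2,\ \eta'_1=\beta,\qquad\text{where }\eta_{i+1}=s_\alpha\eta_i'\text{ and }\eta'_{i+1}=s_\beta\eta_i . \]
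When $m<\infty$, the indices are at most $m$ and $\eta_i'=\eta_{m+1-i}$.

\begin{lemma}\label{lem:ranktwo}
Let $H$ be a half which is not closed. Then there are a plane $P$, a base of $P$, and an integer $1\leq r<m$ such that $\eta_i,\eta_i'\in H$ for all $i\leq r$, but $\eta_{r+1}\notin H$. Moreover, $\eta_{r+1}=\eta_r'+c\alpha$ with $c>0$.
\end{lemma}
\begin{proof}
Choose $P$ so that $H\cap P$ is not closed. The bases of $P$ are the vertices of the Cayley graph of $W_P$, which is a polygon or a line. The two ends of an edge contain opposite roots $\pm\gamma$. Direct the edge toward the end whose root is in $H$.

We claim that there is a sink. In a polygon, opposite edges point in opposite directions around the polygon, so the orientation is not cyclic and has a sink. In a line with no sink, the edges either all point the same way or all point away from one vertex. In both cases $H\cap P$ consists of the roots in an open half-plane, so it is closed, contrary to our choice.

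A sink is a base contained in $H$. Not all of its positive roots are in $H$, since $H\cap P$ is not closed. Take $r$ minimal such that $\eta_{r+1}$ or $\eta'_{r+1}$ is not in $H$. After exchanging $\alpha$ and $\beta$ if needed, $\eta_{r+1}\notin H$. This root is none of $\alpha,\eta_1',\ldots,\eta_r'$, so it lies strictly between $\alpha$ and $\eta'_r$. Since it equals $s_\alpha\eta'_r$, the last claim follows.
\end{proof}

\subsection{Twisted Bruhat orders}\label{sec:twisted}

Let $H=H_B$ be a closed half. Draw an edge $z\to s_\gamma z$ whenever $\gamma\in H$ and $z^{-1}\gamma>0$, and \newword{label} it by the positive one of $\pm\gamma$. The \newword{twisted Bruhat order} $\leq_H$ is the reflexive and transitive closure of these edges. It is a partial order \cite{Dyer1992,Edgar}. The edges for $-H$ are the reverses of the edges for $H$.

Write $N(w)=\{\gamma\in\Phi^+\mid w^{-1}\gamma<0\}$. The \newword{twisted length} is $\ell_H(w)=\ell(w)-2|N(w)\cap B|$. Then $\ell_{-H}=-\ell_H$. If $s$ is a simple reflection with root $\alpha_s$, then $\ell_H(ws)-\ell_H(w)$ is $1$ when $w\alpha_s\in H$ and $-1$ otherwise.

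A \newword{reflection order} is a total order on $\Phi^+$ in which any root in the positive span of two others lies between them. Its initial sections are biclosed, and its reverse is a reflection order.

\subsection{Flag varieties}

Let $G$ be the simply connected minimal split Kac--Moody group of $\fg$ over a field $k$. Let $X$ be its quotient by the standard Borel subgroup. The root group $U_\gamma=\{u_\gamma(t)\mid t\in k\}$ fixes $x_w$ if and only if $w^{-1}\gamma>0$. We use the following standard facts \cite{Tits,Kumar,Marquis,Rousseau}.

\begin{itemize}
\item[(G1)] $X$ is the set of chambers of a building on which $G$ acts, so any two points are joined by a chain of panels. If $\gamma=w\alpha_s$, then the $s$-panel through $x_w$ has $|k|+1$ points and equals
\[ \{x_w\}\sqcup U_\gamma x_{ws}=\{x_{ws}\}\sqcup U_{-\gamma}x_w. \]

\item[(G2)] $X$ is the disjoint union of the Schubert cells $X_y=X_y^{\Phi^+}$. If $\Gamma\subseteq N(y)$ is closed, then $\prod_{\gamma\in\Gamma}U_\gamma$ is a group, with unique factorization in any order. For $\Gamma=N(y)$, this group $U_y$ acts simply transitively on $X_y$. If $\ell(ys)>\ell(y)$, then $X_{ys}$ is the disjoint union, over $x\in X_y$, of the other points of the $s$-panel through $x$.

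\item[(G3)] Suppose that some element of $W$ makes $\gamma$ and $\gamma'$ both positive, and another makes them both negative. Then $[U_\gamma,U_{\gamma'}]$ lies in the group generated by the $U_\eta$ with $\eta\in\ZZ_{>0}\gamma+\ZZ_{>0}\gamma'$. Also, for any real root $\alpha$, we have $u_\alpha(1)\in U_{-\alpha}\,\dot s\,U_{-\alpha}$, where $\dot s$ conjugates each $U_\eta$ to $U_{s_\alpha\eta}$.

\item[(G4)] Fix a regular dominant integral weight $\lambda$, and let $L_\ZZ$ be the standard $\ZZ$-form of the irreducible module $L(\lambda)$. Then $G$ acts on $L_\ZZ\otimes k$, with $u_\gamma(t)$ acting by $\sum_n t^ne_\gamma^n/n!$. Let $\xi_w$ generate the rank one weight space of weight $w\lambda$ in $L_\ZZ$, and let $\varphi_w$ be the corresponding coordinate function. There is an equivariant map from $X$ to the projective space of $L_\ZZ\otimes k$ sending $x_w$ to $k\xi_w$. If $k$ is algebraically closed, then $X$ is an ind-variety in which the zero set of each $\varphi_w$ is closed. If moreover $w^{-1}\gamma<0$, then $x_{s_\gamma w}\in\overline{U_\gamma x_w}$.
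\end{itemize}

By (G4), the function
\begin{equation}\label{eq:poly}
\varphi_v\bigl(u_{\gamma_1}(t_1)\cdots u_{\gamma_n}(t_n)\,\xi_w\bigr)
\end{equation}
is given by a polynomial in $\ZZ[t_1,\ldots,t_n]$ which does not depend on $k$. This will let us pass from $\CC$ to any field.

\section{The weak order on Borel subalgebras}\label{sec:borel}

\subsection{Inversion subalgebras}

\begin{definition}
A \newword{polarization} is a graded subalgebra $\fp$ such that $\fg=\fp\oplus\fh\oplus\fp'$ for some graded subalgebra $\fp'$. We call $\fh\oplus\fp$ a \newword{Borel subalgebra}. A graded subspace of $\fm$ is \newword{Lagrangian} if it is its own annihilator in $\fm$ under $(\cdot|\cdot)$.
\end{definition}

By \eqref{eq:cartan}, a graded subalgebra contained in $\fm$ is isotropic. Two complementary isotropic graded subspaces of $\fm$ are Lagrangian, by counting dimensions in each $\fg_\mu\oplus\fg_{-\mu}$. Conversely, if $\fp$ is a Lagrangian subalgebra, then its orthogonal complement in $\fm$ is the subalgebra $\fp^*$. Hence the polarizations are exactly the Lagrangian subalgebras of $\fm$.

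\begin{definition}
Fix a polarization $\fp_0$. For a graded subspace $\fa\subseteq\fp_0$, let $\fa^\perp$ be its orthogonal complement in $\fp_0$, and put
\[ \fp(\fa)=\fa^\perp\oplus\fa^*. \]
We call $\fa$ an \newword{inversion subalgebra} of $\fp_0$ if $\fa$ and $\fa^\perp$ are both subalgebras. The \newword{weak order based at $\fp_0$} is the set $\Inv(\fp_0)$ of inversion subalgebras, ordered by containment.
\end{definition}

Note that $\fp(\fa)$ is Lagrangian for every graded subspace $\fa\subseteq\fp_0$.

\begin{lemma}\label{lem:bijection}
The map $\fa\mapsto\fp(\fa)$ is a bijection from $\Inv(\fp_0)$ to the set of polarizations $\fp$ with $\fp=(\fp\cap\fp_0)\oplus(\fp\cap\fp_0^*)$. For $\fp_0=\fn^+$, this is the set of all polarizations.
\end{lemma}
\begin{proof}
By \eqref{eq:cartan}, a Lagrangian subspace is a subalgebra if and only if the alternating form $(x|[y,z])$ vanishes on it. Let $\fa\in\Inv(\fp_0)$. Among three vectors taken from $\fa^\perp\cup\fa^*$, two lie in the same one of these subalgebras. Their bracket is then in $\fp(\fa)$, so it annihilates the third. Thus $\fp(\fa)$ is a polarization.

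Conversely, a polarization as in the statement has the form $\fb\oplus\fa^*$ for unique graded subalgebras $\fa,\fb\subseteq\fp_0$. Since it is Lagrangian, $\fb=\fa^\perp$. The last claim holds because polarizations are graded.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $\fa$ be the subalgebra generated by a graded subspace $Z\subseteq\fp_0$, and let $\fb=\fa^\perp$. If $Z\perp[\fb,\fb]$, then $\fa\in\Inv(\fp_0)$.
\end{lemma}
\begin{proof}
Let $z\in Z$ and $t\in\fb$ be homogeneous, and put $y=[z^*,t]$. Since $z\perp t$, equation \eqref{eq:cartan} gives $y\in\fm$. By invariance of the form,
\[ (y\,|\,\fa^*)=(t\,|\,[\fa^*,z^*])\subseteq(\fb\,|\,\fa^*)=0,\qquad (y\,|\,\fb)=(z^*\,|\,[t,\fb])=0. \]
Hence $y$ is in the Lagrangian subspace $\fp(\fa)$. Also $[z^*,\fa^*]\subseteq\fa^*$. So $\fp(\fa)$ is stable under $Z^*$, and therefore under $\fa^*$. It follows that $(\fa^*|[\fb,\fb])=([\fa^*,\fb]\,|\,\fb)=0$. As $[\fb,\fb]\subseteq\fp_0$, this says that $[\fb,\fb]\subseteq\fb$.
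\end{proof}

\begin{theorem}\label{thm:complete}
$\Inv(\fp_0)$ is a complete lattice with the order-reversing involution $\fa\mapsto\fa^\perp$. The join of a family $(\fa_i)$ is the subalgebra which it generates.
\end{theorem}
\begin{proof}
Let $\fa$ be this subalgebra and $\fb=\fa^\perp$. For each $i$ we have $[\fb,\fb]\subseteq[\fa_i^\perp,\fa_i^\perp]\subseteq\fa_i^\perp$. Apply Lemma~\ref{lem:criterion} with $Z=\sum_i\fa_i$. Meets are obtained from joins using the involution.
\end{proof}

From now on we take $\fp_0=\fn^+$.

\subsection{Cover relations}

We write $\fa\lessdot\fa'$ when $\fa'$ covers $\fa$.

\begin{theorem}\label{thm:covers}
If $\fa\lessdot\fa'$ in $\Inv(\fn^+)$, then $\dim\fa'/\fa=1$.
\end{theorem}
\begin{proof}
Put $\fb=\fa^\perp$, $\fb'=(\fa')^\perp$, and $\fd=\fa'\cap\fb$. Then $\fa'=\fa\oplus\fd$ and $\fb=\fb'\oplus\fd$. Choose a nonzero homogeneous $x\in\fd$ whose degree $\mu$ has minimal height. The subalgebras $\fb$ and $\fb'$ agree in all smaller heights. So $[\fb,\fb]_\mu\subseteq\fb'$, and thus $x\perp[\fb,\fb]$.

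By Lemma~\ref{lem:criterion}, $\fa$ and $x$ generate an inversion subalgebra. Since $\fa\lessdot\fa'$, this subalgebra is $\fa'$. The same argument applied to $\fb'\lessdot\fb$ shows that $\fb'$ and $x$ generate $\fb$.

Next we show that $[x,\fa]\perp[x,\fb']$. Let $y\in\fa$ and $z\in\fb'$ have the same degree $\eta$. The Jacobi identity gives
\[ \langle[x,y],[x,z]\rangle=\langle y,[[x^*,x],z]\rangle+\langle[x^*,y],[x^*,z]\rangle. \]
The first term is a multiple of $\langle y,z\rangle=0$. For the second, Lemma~\ref{lem:bijection} gives
\[ [x^*,y]\in\fp(\fa)^*=\fa\oplus\fb^*,\qquad [x^*,z]\in\fp(\fa')=\fb'\oplus(\fa')^*. \]
Both vectors have degree $\eta-\mu$. If this is positive, then they are orthogonal because $\fa\perp\fb'$. If it is zero, then they vanish. If it is negative, then $\mu-\eta$ has smaller height than $\mu$, so $\fb_{\mu-\eta}=\fb'_{\mu-\eta}$ is orthogonal to $\fa'$. The claim follows.

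Finally we prove $\fd_\nu=(\CC x)_\nu$ by induction on the height of $\nu$. By the inductive hypothesis and the generation statements above,
\[ \fa'_\nu=(\fa+\CC x+[x,\fa])_\nu,\qquad \fb_\nu=(\fb'+\CC x+[x,\fb'])_\nu. \]
The space $[x,\fa]$ is orthogonal to $\fb'$ because it lies in $\fa'$. It is orthogonal to $x$ by degree, and to $[x,\fb']$ by the claim. Hence $[x,\fa]_\nu\subseteq\fb^\perp=\fa$, and so $\fa'_\nu=(\fa+\CC x)_\nu$.
\end{proof}

\begin{corollary}\label{cor:chain}
Let $\mathcal C$ be a maximal chain in $\Inv(\fn^+)$ and let $\gamma\in\Phi^+$. Then $\mathcal C$ contains a cover $\fa\lessdot\fa'=\fa\oplus\fg_\gamma$. For such a cover, there is an $\fsl_2^\gamma$-stable graded subalgebra $\fq$ with
\[ \fp(\fa)=\fq\oplus\fg_\gamma,\qquad \fp(\fa')=\fq\oplus\fg_{-\gamma}. \]
\end{corollary}
\begin{proof}
The join of a chain is its union. Root spaces are finite-dimensional, so taking complements shows that the meet of a chain is its intersection. A maximal chain is closed under joins and meets. Let $\fa$ be the union of the members of $\mathcal C$ not containing $\fg_\gamma$, and let $\fa'$ be the intersection of the others. Then $\fa\lessdot\fa'$ by maximality, so $\fa'=\fa\oplus\fg_\gamma$ by Theorem~\ref{thm:covers}.

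Put $\fq=\fp(\fa)\cap\fp(\fa')$. The space $[\fg_\gamma,\fq]$ lies in $\fp(\fa)$. It has no component of degree $\gamma$, since $\fq\cap\fh=0$. So it lies in $\fq$. The same argument applies to $\fg_{-\gamma}$.
\end{proof}

\section{Extended weak order}\label{sec:dyer}

For $\fa\in\Inv(\fn^+)$, define
\[ R(\fa)=\{\gamma\in\Phi^+\mid\fg_\gamma\subseteq\fa\}. \]
Real root spaces are lines, so $R(\fa^\perp)=\Phi^+\setminus R(\fa)$, and the set of real roots of $\fp(\fa)$ is $H_{R(\fa)}$.

\begin{lemma}\label{lem:Rbiclosed}
$R(\fa)$ is biclosed.
\end{lemma}
\begin{proof}
Otherwise, apply Lemma~\ref{lem:ranktwo} to $H_{R(\fa)}$. We obtain roots $\alpha$ and $\eta'_r$ of $\fp(\fa)$ such that $s_\alpha\eta'_r=\eta_r'+c\alpha$, with $c>0$, is not a root of $\fp(\fa)$. But $(\ad e_\alpha)^c$ maps $\fg_{\eta'_r}$ onto $\fg_{s_\alpha\eta'_r}$ by the representation theory of $\fsl_2$. This is a contradiction.
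\end{proof}

\subsection{Reflections}

Fix a simple root $\alpha$ and put $s=s_\alpha$. The subalgebras $\fg_\alpha$ and $\fu_\alpha$ are complementary elements of $\Inv(\fn^+)$. The lattice is the disjoint union of the two intervals $[0,\fu_\alpha]$ and $[\fg_\alpha,\fn^+]$.

The automorphism $\tilde s$ permutes the polarizations. By Lemma~\ref{lem:bijection}, we may define an involution of $\Inv(\fn^+)$ by $\fp(s\cdot\fa)=\tilde s\,\fp(\fa)$. Explicitly,
\[ s\cdot\fa=\begin{cases}\fg_\alpha\oplus\tilde s\fa&\text{if }\fa\subseteq\fu_\alpha,\\ \tilde s(\fa\cap\fu_\alpha)&\text{if }\fa\supseteq\fg_\alpha.\end{cases} \]
This is an order isomorphism between the two intervals, so it preserves the join of any nonempty family contained in one of them. Also, $R(s\cdot\fa)=s\cdot R(\fa)$.

\begin{lemma}\label{lem:wall}
If $\fa\in\Inv(\fn^+)$ is contained in $\fu_\alpha$, then $R(\fa\vee\fg_\alpha)\setminus\{\alpha\}$ is stable under $s$.
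\end{lemma}
\begin{proof}
The subalgebra $\fp(\fa)^*$ contains both $\fg_{-\alpha}$ and $\fa$. Hence $[\fg_{-\alpha},\fa]\subseteq\fp(\fa)^*\cap\fu_\alpha=\fa$. By the Poincar\'e--Birkhoff--Witt theorem, $V=\sum_{j\geq0}(\ad e_\alpha)^j\fa$ is an $\fsl_2^\alpha$-submodule of $\fu_\alpha$. The subalgebra $\mathfrak c$ generated by $V$ is then also a submodule, so $\tilde s\mathfrak c=\mathfrak c$. By Theorem~\ref{thm:complete}, $\fa\vee\fg_\alpha=\fg_\alpha\oplus\mathfrak c$.
\end{proof}

\subsection{Real roots of a join}

Brackets involving imaginary root vectors could, in principle, put unwanted real roots into a join. The next proposition rules this out. It is the heart of the proof of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:key}
Let $d\geq1$, let $B$ be biclosed, and let $(\fa_i)$ be a family in $\Inv(\fn^+)$. If $R(\fa_i)\cap\Phi_d\subseteq B$ for all $i$, then $R(\bigvee_i\fa_i)\cap\Phi_d\subseteq B$.
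\end{proposition}
\begin{proof}
We induct on $d$, proving the statement for all $B$ and all families at once. Put $\fa=\bigvee_i\fa_i$. If $\alpha\notin B$ is simple, then every $\fa_i$ lies in $\fu_\alpha$, so $\fa$ does too. This settles $d=1$.

Let $d\geq2$. By induction, it is enough to consider a root $\gamma\in R(\fa)$ of depth $d$. Choose a simple root $\alpha$ such that $s=s_\alpha$ lowers the depth of $\gamma$. Define
\[ \fa_i'=\begin{cases}\fa_i&\text{if }\alpha\notin B,\\ \fa_i\vee\fg_\alpha&\text{if }\alpha\in B.\end{cases} \]
In either case, $\alpha\in R(\fa_i')$ if and only if $\alpha\in B$. We claim that
\begin{equation}\label{eq:claim}
R(s\cdot\fa_i')\cap\Phi_{d-1}\subseteq s\cdot B.
\end{equation}
The sets $R(s\cdot\fa'_i)$ and $s\cdot B$ agree at $\alpha$. So we must show that if $\beta\in\Phi_{d-1}\setminus\{\alpha\}$ and $s\beta\in R(\fa_i')$, then $s\beta\in B$. Note that $s\beta\in\Phi_d$. If $\fa_i'=\fa_i$, then this is our hypothesis.

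Otherwise, $\alpha\in B$ and $\fa_i\subseteq\fu_\alpha$. The inductive hypothesis, applied to the family $\{\fa_i,\fg_\alpha\}$, gives $R(\fa'_i)\cap\Phi_{d-1}\subseteq B$. This handles the case $s\beta\in\Phi_{d-1}$. If instead $\dep(s\beta)=d$, then $s\beta=\beta+c\alpha$ with $c>0$. Lemma~\ref{lem:wall} gives $\beta\in R(\fa_i')$, and therefore $\beta\in B$. Since $\alpha\in B$ and $B$ is closed, we get $s\beta\in B$. This proves \eqref{eq:claim}.

The $\fa_i'$ all lie in the same one of the two intervals above, so $\bigvee_i s\cdot\fa_i'=s\cdot\bigvee_i\fa_i'$. The real roots of this subalgebra include $s\gamma$, which has depth $d-1$. By \eqref{eq:claim} and the inductive hypothesis for $s\cdot B$, we have $s\gamma\in s\cdot B$. Hence $\gamma\in B$.
\end{proof}

\begin{theorem}\label{thm:surjective}
Every biclosed set $B$ equals $R(\fa)$ for some $\fa\in\Inv(\fn^+)$.
\end{theorem}
\begin{proof}
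We first show that for each $\gamma\in B$ there is an inversion subalgebra $\fa_\gamma$ with $\gamma\in R(\fa_\gamma)\subseteq B$. We induct on $\dep\gamma$, for all $B$ at once. If $\gamma$ is simple, then take $\fg_\gamma$.

Otherwise, let $s=s_\alpha$ lower the depth of $\gamma$. By induction there is an $\fa'$ with $s\gamma\in R(\fa')\subseteq s\cdot B$. If $\alpha\in s\cdot B$, then replace $\fa'$ by $\fa'\vee\fg_\alpha$; by Proposition~\ref{prop:key}, we still have $R(\fa')\subseteq s\cdot B$. Now $R(\fa')$ and $s\cdot B$ agree at $\alpha$, so $R(s\cdot\fa')\subseteq B$. Thus $\fa_\gamma=s\cdot\fa'$ works.

By Proposition~\ref{prop:key} again, $\fa=\bigvee_{\gamma\in B}\fa_\gamma$ has $R(\fa)=B$.
\end{proof}

Lemmas~\ref{lem:bijection} and~\ref{lem:Rbiclosed} and Theorem~\ref{thm:surjective} prove the equivalence of (a) and (b) in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
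The first claim is Theorem~\ref{thm:complete}. The set $R(\bigvee_i\fa_i)$ is a biclosed upper bound for the sets $R(\fa_i)$, and it is the least one by Proposition~\ref{prop:key}. Since $R$ is surjective, $\Dyer(W)$ has all joins and $R$ preserves them. Taking complements gives the same statements for meets.
\end{proof}

\begin{corollary}\label{cor:section}
Every biclosed set $B$ is an initial section of a reflection order.
\end{corollary}
\begin{proof}
Choose $\fa$ with $R(\fa)=B$ and a maximal chain through $\fa$. By Corollary~\ref{cor:chain}, the positive real roots enter this chain one at a time. This defines a total order $\prec$ with $B$ as an initial section. The sets $\{\beta\mid\beta\prec\gamma\}$ and $\{\beta\mid\beta\preceq\gamma\}$ are biclosed by Lemma~\ref{lem:Rbiclosed}, so $\prec$ is a reflection order.
\end{proof}

\begin{remark}
Proposition~\ref{prop:key} and its dual show that agreement on $\Phi_d$ is a complete lattice congruence on $\Dyer(W)$. It has finitely many classes. So $\Dyer(W)$ is profinite, as conjectured in \cite{Barkley}.
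\end{remark}

\begin{example}
Let $\fg$ be affine $\fsl_2$, and let $e,h,f$ be the standard basis of $\fsl_2$. For any set $J$ of positive integers, the span of $\{et^j\mid j\geq0\}\cup\{ht^j\mid j\in J\}$ is an inversion subalgebra. All of these subalgebras have the same real roots. They are analogous to the TITOs which differ by reversing blocks of size one.
\end{example}

\section{Bruhat decompositions}\label{sec:flag}

\subsection{The cells}

\begin{lemma}\label{lem:cover}
For any half $H$, we have $X=\bigcup_wX_w^H$.
\end{lemma}
\begin{proof}
One of $\pm w\alpha_s$ is in $H$. So by (G1), the $s$-panel through $x_w$ lies in $X_w^H\cup X_{ws}^H$. Translating by $U_H$, we see that $\bigcup_wX_w^H$ contains every panel that it meets. It is therefore all of $X$.
\end{proof}

\begin{lemma}\label{lem:minor}
Let $\fp$ be a polarization with real roots $H$, and let $w\in W$. Then $w\lambda$ is not a weight of $\fp\,\cU(\fp)\xi_w$. Over any field, $\varphi_w(u\xi_w)=1$ for all $u\in U_H$.
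\end{lemma}
\begin{proof}
Write $\fp=\fp^-\oplus\fp^+$, where $\fp^\pm$ is the sum of the $\fp_\mu$ with $\pm w^{-1}\mu>0$. These are subalgebras, and $\fp^+\xi_w=0$. By the Poincar\'e--Birkhoff--Witt theorem, $\fp\,\cU(\fp)\xi_w=\fp^-\cU(\fp^-)\xi_w$, which does not have the weight $w\lambda$.

Over $\CC$, we have $u\xi_w-\xi_w\in\fp\,\cU(\fp)\xi_w$. So for $v=w$ and $\gamma_i\in H$, the integer polynomial \eqref{eq:poly} is the constant $1$. The result follows for every field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We already know that (a) and (b) are equivalent. Write $H=H_B$.

(b)$\implies$(c): The cells are orbits, and they cover $X$ by Lemma~\ref{lem:cover}. If $x_v=ux_w$ with $u\in U_H$, then $\varphi_w(\xi_v)\neq0$ by Lemma~\ref{lem:minor}. Hence $v=w$.

(c)$\implies$(a): Suppose that $H$ is not closed, and take $P,\alpha,r$ as in Lemma~\ref{lem:ranktwo}. Put $\gamma=\eta_{r+1}$, so that $-\gamma\in H$. Let $V\subseteq U_H$ be the group generated by $U_{\eta'_1},\ldots,U_{\eta'_r}$.

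For $i\leq r$, the roots $-\alpha$ and $\eta'_i$ are both positive for one base of $P$ and both negative for another. The roots strictly between them are $\eta'_1,\ldots,\eta'_{i-1}$. By (G3), $U_{-\alpha}$ normalizes $V$. Write $u_\alpha(1)=g\dot sg'$ with $g,g'\in U_{-\alpha}$. Since $\alpha\in H$ and $s_\alpha\eta'_r=\gamma$, we have
\[ U_H\supseteq u_\alpha(1)\,V\,u_\alpha(1)^{-1}=g\dot sV\dot s^{-1}g^{-1}\supseteq gU_\gamma g^{-1}. \]

There are $y,y'\in W_P$ such that $y^{-1}$ and $(y')^{-1}$ make exactly the first $r$, respectively the first $r+1$, of the roots $\eta_i$ negative. A shortest path from $y$ to $y'$ in the Cayley graph of $W$ crosses the wall of $\gamma$, and it does not cross the wall of $\alpha=\eta_1$. So there are $w\in W$ and a simple reflection $s$ with
\[ w\alpha_s=\gamma,\qquad w^{-1}\alpha<0,\qquad (ws)^{-1}\alpha<0. \]
Then $g$ fixes $x_w$ and $x_{ws}$, and so it stabilizes their panel. By (G1), $gU_\gamma g^{-1}$ is transitive on this panel minus $x_w$, and $U_{-\gamma}$ is transitive on this panel minus $x_{ws}$. Both groups lie in $U_H$, and the panel has at least three points. Hence $X_w^H=X_{ws}^H$, so (c) fails.
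\end{proof}

For a closed half $H$ we can now define $\rho_H:X\to W$ by $x\in X^H_{\rho_H(x)}$. This is a retraction of the building onto its standard apartment. Translating (G1) by $U_H$ gives the following property.
\begin{itemize}
\item[(P)] On each $s$-panel, $\rho_H$ takes two values $w$ and $ws$. If they are named so that $w\alpha_s\in H$, then $w$ is taken exactly once.
\end{itemize}

\subsection{The closure order}

Example~\ref{ex:tito} shows that there may be no cocharacter contracting the cells. We will instead follow $\rho_H(x)$ as $H$ moves along a maximal chain of Borel subalgebras.

\begin{lemma}\label{lem:finite}
For each $x\in X$ there is a finite set $F=-F$ of real roots such that $\rho_H(x)$ depends only on $H\cap F$, as $H$ ranges over the closed halves.
\end{lemma}
\begin{proof}
If $\rho_H(x)=w$, then $x=u_{\gamma_1}(t_1)\cdots u_{\gamma_n}(t_n)x_w$ for some $\gamma_i\in H$. Every closed half containing $\gamma_1,\ldots,\gamma_n$ gives the same value $w$. So $H\mapsto\rho_H(x)$ is locally constant on the set of closed halves, which is a compact subset of $\{0,1\}^\Phi$.
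\end{proof}

\begin{lemma}\label{lem:jump}
Let $k=\CC$, and let $\fa\lessdot\fa'=\fa\oplus\fg_\gamma$ be as in Corollary~\ref{cor:chain}. Put $H=H_{R(\fa)}$ and $H'=H_{R(\fa')}$. Let $x\in X$, $z=\rho_H(x)$, and $z'=\rho_{H'}(x)$. Then either $z=z'$, or else $z=s_\gamma z'$ and $(z')^{-1}\gamma>0$.
\end{lemma}
\begin{proof}
Take $\fq$ as in Corollary~\ref{cor:chain}. It is an ideal in the subalgebra $\fr=\fq\oplus\fh\oplus\fg_\gamma\oplus\fg_{-\gamma}$. For $y\in W$, put $M_y=\cU(\fr)\xi_y$.

One of $\fg_{\pm\gamma}$ kills $\xi_y$. So $M_y=\cU(\fp)\xi_y$, where $\fp$ is whichever of $\fp(\fa),\fp(\fa')$ contains the other of these two root spaces. By Lemma~\ref{lem:minor}, $\xi_y\notin\fq M_y$. Hence $M_y/\fq M_y$ is an irreducible finite-dimensional $\fsl_2^\gamma$-module with extreme weights $y\lambda$ and $s_\gamma y\lambda$.

There are $u\in U_H$ and $u'\in U_{H'}$ such that $u\xi_z$ and $u'\xi_{z'}$ are proportional. Both groups preserve each $M_y$, so $M_z=M_{z'}$. Call this module $M$. Comparing extreme weights gives $z\in\{z',s_\gamma z'\}$.

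Suppose that $z=s_\gamma z'$ and $(z')^{-1}\gamma<0$. Then $U_\gamma$ fixes $\xi_z$ and $U_{-\gamma}$ fixes $\xi_{z'}$. The root groups belonging to $\fq$ act trivially on $M/\fq M$. So in this quotient, $u\xi_z=\xi_z$ and $u'\xi_{z'}=\xi_{z'}$. These are nonzero vectors of different weights, so they are not proportional, a contradiction.
\end{proof}

\begin{proposition}\label{prop:support}
Let $H=H_B$ be a closed half. Over any field, $\varphi_v$ vanishes on $X_w^H$ unless $v\leq_Hw$.
\end{proposition}
\begin{proof}
The claim is the vanishing of certain polynomials \eqref{eq:poly}, so we may take $k=\CC$. Translating by a representative of $v^{-1}$ replaces $(H,v,w)$ by $(v^{-1}H,1,v^{-1}w)$ and respects the twisted edges. So we may assume that $v=1$.

Let $x\in X_w^H$ with $\varphi_1(x)\neq0$. For $y\neq1$, the vectors in $U_{-\Phi^+}\xi_y$ have no component of weight $\lambda$. Hence $\rho_{-\Phi^+}(x)=1$.

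Choose $\fa$ with $R(\fa)=B$ and a maximal chain through $\fa$. Move down this chain from $\fn^+$ to $\fa$, so that the half moves from $-\Phi^+$ to $H$. By Corollary~\ref{cor:chain} and Lemma~\ref{lem:finite}, the retraction of $x$ can change only at finitely many covers. Each of them removes a single root $\gamma\in\Phi^+\setminus B\subseteq H$. By Lemma~\ref{lem:jump}, each change has the form $z'\mapsto s_\gamma z'$ with $(z')^{-1}\gamma>0$, which is an edge for $H$. These edges form a path from $1$ to $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}(a)]
Let $Y$ be the closed set on which $\varphi_v$ vanishes for all $v\not\leq_Hw$. If $y\leq_Hw$, then $X_y^H\subseteq Y$ by Proposition~\ref{prop:support}. If $y\not\leq_Hw$, then $X_y^H\cap Y=\varnothing$ by Lemma~\ref{lem:minor}. Hence $Y=\bigsqcup_{y\leq_Hw}X_y^H$, and this set contains $\overline{X_w^H}$.

Conversely, let $z\to y=s_\gamma z$ be an edge with $\gamma\in H$. Then $y^{-1}\gamma<0$, so $x_z\in\overline{U_\gamma x_y}$ by (G4). Since $\overline{X_y^H}$ is $U_H$-stable, it contains $\overline{X_z^H}$. Applying this along paths ending at $w$ gives $Y\subseteq\overline{X_w^H}$.
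\end{proof}

\subsection{Counting points}

Let $k=\FF_q$ and $Q=q^{1/2}-q^{-1/2}$. We write $[\,\cdot\,]$ for the indicator of a condition. In a real vector space with basis $(b_w)_{w\in W}$, define for each closed half $H$ the vectors
\[ E_y^H=\sum_wq^{-(\ell(y)+\ell_H(w))/2}\,\bigl|X_y\cap X_w^H\bigr|\,b_w. \]
For simple reflections $s$ and positive roots $\gamma$, define operators
\[ T_s^Hb_w=b_{ws}+Q\,[w\alpha_s\notin H]\,b_w,\qquad \theta_\gamma b_w=b_w+Q\,[w^{-1}\gamma<0]\,b_{s_\gamma w}. \]

Suppose that $\rho_H(x)=w$, and consider the other $q$ points of the $s$-panel through $x$. By (P), if $w\alpha_s\in H$ then they all retract to $ws$. If $w\alpha_s\notin H$, then one retracts to $ws$ and $q-1$ retract to $w$. Together with (G2), this gives
\begin{equation}\label{eq:recursion}
E_1^H=b_1,\qquad E_{ys}^H=T_s^HE_y^H\quad\text{if }\ell(ys)>\ell(y).
\end{equation}

\begin{lemma}\label{lem:intertwine}
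Let $B$ and $B'=B\sqcup\{\gamma\}$ be biclosed, with halves $H$ and $H'$. Then $E_y^{H'}=\theta_\gamma E_y^H$ for all $y$.
\end{lemma}
\begin{proof}
Since $\theta_\gamma b_1=b_1$, by \eqref{eq:recursion} it is enough to show that $\theta_\gamma T_s^Hb_w=T_s^{H'}\theta_\gamma b_w$ for all $s$ and $w$.

First, $H\cap H'$ is $s_\gamma$-stable. Indeed, if $\beta\in H\cap H'$, then $s_\gamma\beta$ lies in the cone spanned by $\beta$ and one of $\pm\gamma$. So it is in $H$ or in $H'$. It is not $\pm\gamma$, so it is in both.

Suppose that $w\alpha_s\neq\pm\gamma$. Put $\chi=[w\alpha_s\notin H]$ and $\epsilon=[w^{-1}\gamma<0]$. Then $\chi=[w\alpha_s\notin H']=[s_\gamma w\alpha_s\notin H']$ and $\epsilon=[(ws)^{-1}\gamma<0]$. So both sides equal
\[ b_{ws}+Q\chi b_w+Q\epsilon\,(b_{s_\gamma ws}+Q\chi b_{s_\gamma w}). \]
In the remaining cases, $s_\gamma w=ws$. If $w\alpha_s=\gamma$, then both sides equal $b_{ws}+Qb_w$. If $w\alpha_s=-\gamma$, then both sides equal $(1+Q^2)b_{ws}+Qb_w$.
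\end{proof}

\begin{proposition}\label{prop:paths}
Let $H=H_B$, where $B$ is an initial section of a reflection order $\prec$. The coefficient of $b_w$ in $E_y^H$ is $\sum Q^r$, summed over the paths $y=z_0\to\cdots\to z_r=w$ whose labels lie in $B$ and increase under $\prec$.
\end{proposition}
\begin{proof}
Let $F_y$ be the finite union of the sets $N(z)$, for $z\leq y$ in the ordinary Bruhat order. By \eqref{eq:recursion}, $E_y^H$ depends only on $B\cap F_y$. List this set as $\gamma_1\prec\cdots\prec\gamma_n$. Apply Lemma~\ref{lem:intertwine} to each pair of initial sections $\{\beta\mid\beta\prec\gamma_i\}\subset\{\beta\mid\beta\preceq\gamma_i\}$. Since $E_y^{\Phi^+}=b_y$, we get
\[ E_y^H=\theta_{\gamma_n}\cdots\theta_{\gamma_1}b_y. \]
An edge with label $\gamma\in B$ is exactly a step $z\to s_\gamma z$ with $\gamma\in N(z)$. Such steps descend in the ordinary Bruhat order, so the paths in the statement have all their labels in $F_y$. Expanding the product gives the claim.
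\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}(b)]
A suitable reflection order exists by Corollary~\ref{cor:section}. Fix $y\in W$. By (G2), the closed sets $N(y)\cap H$ and $N(y)\cap(-H)$ give subgroups $A$ and $A'$ of $U_y$. They satisfy $A\cap A'=1$ and $|A|\,|A'|=|U_y|=q^{\ell(y)}$. So the map
\[ U_y\to(A\backslash U_y)\times(A'\backslash U_y),\qquad u\mapsto(Au,A'u), \]
is injective, and hence bijective. Now $\rho_H(ux_y)$ depends only on $Au$, and $\rho_{-H}(ux_y)$ depends only on $A'u$. Therefore
\[ \bigl|X_y\cap X_w^H\cap X_v^{-H}\bigr|=q^{-\ell(y)}\,\bigl|X_y\cap X_w^H\bigr|\,\bigl|X_y\cap X_v^{-H}\bigr|=q^{(\ell_H(w)-\ell_H(v))/2}\,c\,c', \]
where $c$ is the coefficient of $b_w$ in $E_y^H$ and $c'$ is the coefficient of $b_v$ in $E_y^{-H}$.

By Proposition~\ref{prop:paths}, $c$ is the sum of $Q^r$ over the increasing paths from $y$ to $w$ with labels in $B$. Apply the same proposition to $\Phi^+\setminus B$ and the reverse of $\prec$, and read the resulting paths backward. This shows that $c'$ is the sum of $Q^r$ over the increasing paths for $H$ from $v$ to $y$ with labels in $\Phi^+\setminus B$.

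Every $\prec_B$-increasing path from $v$ to $w$ splits uniquely into two such paths. Summing over $y$ and using $Q=q^{-1/2}(q-1)$ gives the formula.
\end{proof}

\begin{example}
For affine $\fsl_2$, the building is a tree and the standard apartment is a line. Let $H$ be a half directing every edge of the Cayley graph the same way. Then $\rho_H$ and $\rho_{-H}$ are the retractions from the two ends of the line. For $v\neq w$, every $\prec_B$-increasing path from $v$ to $w$ is a single edge. So $X_w^H\cap X_v^{-H}$ has $q^{d-1}(q-1)$ points if $\ell_H(w)-\ell_H(v)=2d-1>0$, and it is empty otherwise. These points are the edges of the tree which lie $d$ steps off the line along a branch at one fixed vertex.
\end{example}

\end{document}
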